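\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Zeros of nonnegative ternary forms]{Nonnegative ternary forms with the
maximal number of zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
If a nonnegative ternary form of degree $2k$ has finitely many zeros in the real
projective plane, then it has at most $\frac32k(k-1)+1$ of them by an inequality
of Petrovsky. This bound is known to be attained for $k\leq4$, while the best
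examples of large degree have about $\frac43k^2$ zeros. We prove that the bound
is attained for every $k$. This solves the ternary case of a problem posed by
Choi, Lam and Reznick in 1980. It also determines, to leading order, the number
of nodes that a positive cubature rule in the plane needs in the worst case.
\end{abstract}

\maketitle

\section*{Introduction}
A form $f\in\R[x,y,z]$ is called \textit{nonnegative} if it takes no negative
value on $\R^3$. By a \textit{zero} of $f$ we mean a point of $\PP^2(\R)$ at
which $f$ vanishes. Zeros have been the main tool for comparing nonnegative
forms with sums of squares since the work of Hilbert \cite{hilbert}. A sum of
squares of degree $2k$ with finitely many zeros has at most $k^2$ of them. On
the other hand, Robinson found a nonnegative sextic with exactly ten zeros
\cite{robinson}.

Let $Z(k)$ be the largest finite number of zeros of a nonnegative ternary form
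of degree $2k$. Choi, Lam and Reznick posed the problem of determining this
number, together with its analogues in more variables \cite{clr}. The complement
of a finite set in $\PP^2(\R)$ is connected, so a form with finitely many zeros
does not change sign. Thus $Z(k)$ is also the largest finite number of real
points of a real plane curve of degree $2k$.

The best upper bound comes from the topology of real curves. The real locus of a
nonsingular plane curve of even degree is a disjoint union of ovals. An oval is
\textit{even} or \textit{odd} according to the parity of the number of ovals
that surround it.

\begin{theorem}[\cite{petrovsky}]\label{petrovsky}
If a nonsingular real plane curve of degree $2k$ has $p$ even ovals and $n$ odd
ovals, then
\[ p-n\leq N(k):=\frac32k(k-1)+1. \]
\end{theorem}

It is a known consequence that $Z(k)\leq N(k)$, see \cite{bhors,bdim}. To our
knowledge, the strongest lower bounds are those of Brugall\'e, Degtyarev,
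Itenberg and Mangolte \cite{bdim}. They give $Z(k)\geq(\frac43-o(1))k^2$, and
they leave the value of $Z(k)$ open for all $k\geq5$. We show that
\[ Z(k)=\frac32k(k-1)+1\qquad\text{for every }k\geq1, \]
see Theorem~\ref{main}. The construction is guided by the identity
\begin{equation}\label{eqn:split}
 N(k)=k^2+\frac{(k-1)(k-2)}{2}.
\end{equation}
Our form is close to $g^2$, where $g=0$ is a rational curve of degree $k$ whose
nodes are all isolated in the real locus. Each node gives one zero, and the real
branch of the curve gives $k^2$ more.

The paper has four sections. Section~\ref{sec:bounds} recalls the earlier
results and the proof of the upper bound. In Section~\ref{sec:curve}, we write
down the rational curve and locate its nodes by means of roots of unity. In
Section~\ref{sec:contact}, we find a form of degree $2k$ which is negative at
the nodes and has $k^2$ double zeros on the real branch. In
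Section~\ref{sec:main}, we use this form to perturb $g^2$, prove the main
theorem, and give two applications.

\section{The known bounds}\label{sec:bounds}
The sum of two squares
\[ \prod_{j=1}^k(x-jz)^2+\prod_{j=1}^k(y-jz)^2 \]
shows that $Z(k)\geq k^2$. Choi, Lam and Reznick prove that $Z(2)=4$ and
$Z(3)=10$. By substituting polynomials into Robinson's sextic, they obtain
$Z(3k)\geq10k^2$. They also show that $Z(k)/(2k)^2$ converges to a limit between
$5/18$ and $1/2$ \cite{clr}. Brugall\'e, Degtyarev, Itenberg and Mangolte prove
that $Z(4)=19$, $Z(5)\geq30$ and $Z(6)\geq45$. Their asymptotic construction,
which uses patchworking, shows that the limit is at least $1/3$ \cite{bdim}.

The following lemma shows that the limit is at most $3/8$. It is not new, and we
include a proof for completeness.

\begin{lemma}\label{upper}
We have $Z(k)\leq N(k)$ for every $k\geq1$.
\end{lemma}
\begin{proof}
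Let $f$ be a nonnegative form of degree $2k$ with exactly $r$ zeros. The
function $F=f/(x^2+y^2+z^2)^k$ on $\PP^2(\R)$ is smooth and semialgebraic, so it
has finitely many critical values. Choose $c>0$ smaller than all the positive
ones. Around the zeros, choose disjoint closed discs $D_1,\ldots,D_r$ on which
$F<c$. The only critical point of $F$ in $D_i$ is the zero. Now choose
$\varepsilon\in(0,c)$ so that $F>\varepsilon$ outside the interiors of these
discs.

The level set $F=\varepsilon$ is a smooth curve with at least one oval in each
$D_i$. Every such oval surrounds a critical point, hence it surrounds the zero.
Two ovals in $D_i$ would therefore bound an annulus, and this annulus would
contain another critical point. Thus the real locus of
$f-\varepsilon(x^2+y^2+z^2)^k$ consists of $r$ ovals lying outside each other. A
small change of the coefficients makes the complex curve nonsingular and keeps
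this arrangement. Theorem~\ref{petrovsky} gives $r\leq N(k)$.
\end{proof}

\begin{remark}
Several ingredients of our construction have appeared before. The perturbation
of a double curve is a classical way to produce ovals, going back to Wiman
\cite{wiman}. Nonnegative sextics with ten zeros are obtained in
\cite{reznick,kunert} from pencils that contain the square of a cubic. The
curves of Section~\ref{sec:curve} are instances of the rational Harnack curves
of Kenyon and Okounkov \cite{kenyon}. Their local model $w\mapsto(w+1/w,w^\ell)$
is the Chebyshev deformation pattern of tropical geometry \cite{shustin}. We do
not use any result of these papers. The essential new step is
Theorem~\ref{contact}.
\end{remark}

\section{The rational curve with solitary nodes}\label{sec:curve}
Fix an integer $k\geq1$ and put $\gamma=(k-1)(k-2)/2$. We identify $\R^2$ with
the chart $z=1$, and we evaluate forms at points of $\R^2$ in this chart. A real
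point of a real plane curve is a \textit{solitary node} if it is an ordinary
double point whose two tangents are not real. Equivalently, the Taylor expansion
of the equation at this point begins with a definite quadratic form.

Let $q>0$ be a small real number. Consider the polynomials
\begin{equation}\label{eqn:param}
 x(t)=\prod_{j=1}^k\left(1-q^{2j-1}t\right),\qquad
 y(t)=\prod_{j=1}^k\left(1+q^{2j-1}t\right).
\end{equation}
The map $t\mapsto(x(t),y(t))$ extends to a morphism $\nu:\PP^1\rightarrow\PP^2$.
Let $C$ be its image. The only preimage of $\nu(\infty)$ is $\infty$. Moreover
$\nu$ is an immersion there, because
\[ \frac{x(t)}{y(t)}=(-1)^k\Bigl(1-\frac2t\sum_{j=1}^kq^{1-2j}+O(t^{-2})\Bigr). \]
It follows that $\nu$ is birational onto $C$. Thus $C$ is an irreducible
rational curve of degree $k$ with normalization $\nu$. Let $g$ be a real form of
degree $k$ which defines $C$.

We look for the nodes of $C$ at the scales $|t|\approx q^{-2\ell}$. For
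$1\leq\ell\leq k-1$, define
\[ \theta_\ell(q,w)=\prod_{j=1}^{\ell}\left(1+q^{2j-1}w^{-1}\right)
\prod_{j=1}^{k-\ell}\left(1+q^{2j-1}w\right)=1+q(w+w^{-1})+O(q^2). \]
Substitute $t=q^{-2\ell}w$ in \eqref{eqn:param}, and take the large term out of
each of the first $\ell$ factors. We obtain
\begin{equation}\label{eqn:scale}
\begin{aligned}
 x(q^{-2\ell}w)&=(-1)^\ell q^{-\ell^2}w^\ell\,\theta_\ell(-q,w),\\
 y(q^{-2\ell}w)&=q^{-\ell^2}w^\ell\,\theta_\ell(q,w).
\end{aligned}
\end{equation}
The nodes will be indexed by the set
\[ I=\{(\ell,m) \mathrel| 2\leq\ell\leq k-1,\ 1\leq m\leq\ell-1\}, \]
which has $\gamma$ elements. For $(\ell,m)\in I$, put
$\zeta_{\ell,m}=e^{\pi im/\ell}$.

\begin{lemma}\label{nodes}
For each $(\ell,m)\in I$ there is a smooth complex valued function
$w_{\ell,m}(q)$, defined for real $q$ near $0$, with
$w_{\ell,m}(0)=\zeta_{\ell,m}$ and with the following property. If $q>0$ is
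small and
\[ \tau_{\ell,m}=q^{-2\ell}w_{\ell,m}(q), \]
then the points $P_{\ell,m}=\nu(\tau_{\ell,m})$ are $\gamma$ distinct solitary
nodes of $C$ in $\R^2$. The curve $C$ has no other singular point.
\end{lemma}
\begin{proof}
Fix $\ell$. On the open set $y\neq0$ we use the real coordinates
\[ u=\frac{1-(-1)^\ell x/y}{2q},\qquad v=q^{\ell^2}y. \]
By \eqref{eqn:scale}, their values at $\nu(q^{-2\ell}w)$ are
\[ u(q,w)=\frac{\theta_\ell(q,w)-\theta_\ell(-q,w)}{2q\,\theta_\ell(q,w)},
\qquad v(q,w)=w^\ell\theta_\ell(q,w). \]
Both functions are holomorphic near $(0,\zeta_{\ell,m})$, and
\[ u(0,w)=w+w^{-1},\qquad v(0,w)=w^\ell. \]
Write $w=e^{r+i\phi}$. Then
\[ \im u(0,w)=2\sinh r\,\sin\phi,\qquad \im v(0,w)=e^{\ell r}\sin\ell\phi. \]
These two functions vanish at $(r,\phi)=(0,\pi m/\ell)$. Their Jacobian matrix
at this point is diagonal, with the nonzero entries $2\sin(\pi m/\ell)$ and
$(-1)^m\ell$. The implicit function theorem gives a smooth solution
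$w=w_{\ell,m}(q)$ of the equations $\im u=\im v=0$. Therefore
$P_{\ell,m}\in\R^2$. Since $\tau_{\ell,m}$ is not real, this point has the two
distinct preimages $\tau_{\ell,m}$ and $\bar\tau_{\ell,m}$.

As $q\rightarrow0$, we have $|y(\tau_{\ell,m})|\sim q^{-\ell^2}$. This separates
the points with different $\ell$. For a fixed $\ell$, the coordinate $u$ of
$P_{\ell,m}$ tends to $2\cos(\pi m/\ell)$. This separates the points with
different $m$.

With $\zeta=\zeta_{\ell,m}$, the slope $du/dv$ of the branch at $\tau_{\ell,m}$
tends to $(\zeta-\zeta^{-1})/(\ell\zeta^\ell)$, which is not real. Hence the
branches at $\tau_{\ell,m}$ and $\bar\tau_{\ell,m}$ are smooth and have distinct
conjugate tangents. By the genus formula, the $\delta$-invariants of the
singular points of $C$ add up to $\gamma$. We have found $\gamma$ singular
points. Thus each of them has $\delta$-invariant one, so it is an ordinary node,
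and there are no others.
\end{proof}

Let $\mc{P}$ be the set of nodes. A smooth real point of $C$ has a unique
preimage under $\nu$, which must be real. Hence $C(\R)$ is the disjoint union of
$\mc{P}$ and the smooth closed curve
\[ B=\nu(\PP^1(\R)). \]
The gradient of $g$ does not vanish on $B$. The next lemma allows us to
construct ternary forms from polynomials in one variable.

\begin{lemma}\label{descent}
Let $d\geq1$ and let $H\in\R[t]$ be of degree at most $dk$. Suppose that
$H(\tau_{\ell,m})$ is real for every $(\ell,m)\in I$. Then there is a real form
$h$ of degree $d$ such that $h(x(t),y(t),1)=H(t)$.
\end{lemma}
\begin{proof}
Use $z^d$ to trivialize $\mc{O}(d)$ on the affine chart. The polynomial $H$ is
then a global section of $\nu^*\mc{O}_C(d)=\mc{O}_{\PP^1}(dk)$. Since $H$ has
real coefficients, it takes the same value at $\tau_{\ell,m}$ and
$\bar\tau_{\ell,m}$. All singular points of $C$ are ordinary nodes, so $H$
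descends to a section of $\mc{O}_C(d)$. This section is the restriction of a
form of degree $d$, because $H^1(\PP^2,\mc{O}(d-k))=0$. We take the real parts
of the coefficients of that form.
\end{proof}

\section{The contact form}\label{sec:contact}
We want to apply Lemma~\ref{descent} to the square of a real polynomial $s$.
This is possible if each value $s(\tau_{\ell,m})$ is real or purely imaginary.
In the second case the resulting form is negative at the node, although it is
nonnegative on $B$. We need the second case at every node.

These are $\gamma$ linear conditions on $s$. In degree $k^2$, a count of
dimensions allows us to prescribe only about $k^2/2$ real roots. The position of
the nodes in Lemma~\ref{nodes} makes it possible to have all the roots real.

\begin{theorem}\label{contact}
Let $q>0$ be sufficiently small. There is a polynomial $s\in\R[t]$ of degree
$k^2$, with $k^2$ distinct real roots, such that $s(\tau_{\ell,m})$ is purely
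imaginary and nonzero for every $(\ell,m)\in I$.
\end{theorem}
\begin{proof}
We place $2\ell$ roots at the scale $q^{-2\ell}$ for $1\leq\ell\leq k-1$, and
the remaining $k$ roots at the scale $q^{-2k}$.

For $2\leq\ell\leq k-1$, let $c_\ell$ be a real polynomial of degree at most
$\ell-2$, and let $c_1=0$. The coefficients of these polynomials form a vector
$c\in\R^\gamma$. For $1\leq\ell\leq k-1$, define
\[ A_\ell(w)=(1-w^2)\prod_{j=2}^{\ell}(1-jw)\Bigl(1-\frac wj\Bigr)
+w^\ell c_\ell(w+w^{-1}). \]
The last summand involves only the monomials $w^2,\ldots,w^{2\ell-2}$. Thus, for
every $c$, the polynomial $A_\ell$ has degree $2\ell$, constant term $1$ and
leading coefficient $-1$. For $c=0$, its roots are the $2\ell$ distinct real
numbers
\[ \pm1,\quad 2,\ldots,\ell,\quad 1/2,\ldots,1/\ell. \]
Put $A_k(w)=\prod_{j=1}^k(1-w/j)$ and
\begin{equation}\label{eqn:s}
 s(t)=\prod_{j=1}^kA_j(q^{2j}t).
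\end{equation}
The degree of $s$ is $k(k-1)+k=k^2$. If $c$ is close to $0$, then the roots of
each $A_j$ are real and simple, and they stay in a fixed compact subset of
$\R\setminus\{0\}$. If $q$ is also small, then different factors in
\eqref{eqn:s} have no common root. So $s$ has $k^2$ distinct real roots whenever
$c$ and $q>0$ are small. In particular $s(\tau_{\ell,m})\neq0$.

It remains to find a small $c$ such that $\re s(\tau_{\ell,m})=0$ for all
$(\ell,m)\in I$. Substitute $t=q^{-2\ell}w$ in \eqref{eqn:s}. The factors with
$j\neq\ell$ become
\begin{align*}
 A_j(q^{2(j-\ell)}w)&=1+O(q^2) &&\text{if } j>\ell,\\
 A_j(q^{2(j-\ell)}w)&=-\bigl(q^{2(j-\ell)}w\bigr)^{2j}\bigl(1+O(q^2)\bigr)
 &&\text{if } j<\ell.
\end{align*}
Here each $O(q^2)$ is a polynomial in $q$, $c$, $w$ and $w^{-1}$ which is
divisible by $q^2$. Since $\sum_{j<\ell}2j=\ell(\ell-1)$, we get
\[ s(q^{-2\ell}w)=\lambda_\ell(q)\,w^{\ell(\ell-1)}A_\ell(w)\,E_\ell(q,c,w). \]
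In this formula $\lambda_\ell(q)$ is a power of $q$ up to sign, and $E_\ell$ is
a polynomial in $q$, $c$, $w$ and $w^{-1}$ with $E_\ell(0,c,w)=1$. Thus the
equations to be solved are $\Psi_{\ell,m}(q,c)=0$, where
\[ \Psi_{\ell,m}(q,c)=\re\left(w^{\ell(\ell-1)}A_\ell(w)\,E_\ell(q,c,w)\right)
\quad\text{with } w=w_{\ell,m}(q). \]
These functions are smooth near $(0,0)$, including at $q=0$.

We compute them at $q=0$. Let $\zeta=\zeta_{\ell,m}$. Then
$\zeta^{\ell^2}=(-1)^{\ell m}$, and therefore
\[ \zeta^{\ell(\ell-1)}A_\ell(\zeta)=(-1)^{\ell m}\Bigl((\zeta^{-1}-\zeta)
\prod_{j=2}^\ell\bigl(\zeta+\zeta^{-1}-j-j^{-1}\bigr)
+c_\ell(\zeta+\zeta^{-1})\Bigr). \]
Inside the parentheses, the first summand is purely imaginary and the second is
real. Hence
\[ \Psi_{\ell,m}(0,c)=(-1)^{\ell m}\,c_\ell\bigl(2\cos(\pi m/\ell)\bigr). \]
A polynomial of degree at most $\ell-2$ is determined by its values at the
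$\ell-1$ distinct points $2\cos(\pi m/\ell)$. So the map
$c\mapsto(\Psi_{\ell,m}(0,c))_{(\ell,m)\in I}$ is a linear automorphism of
$\R^\gamma$. By the implicit function theorem, the system has a solution $c(q)$
for all small $q$, and $c(q)\rightarrow0$ as $q\rightarrow0$.
\end{proof}

From now on, we fix a value of $q$ for which Lemma~\ref{nodes} and
Theorem~\ref{contact} hold. Let $\mc{Q}\subset B\cap\R^2$ be the image of the
roots of $s$ under $\nu$, and let $\Sigma=\mc{P}\cup\mc{Q}$. By
\eqref{eqn:split}, we have
\[ |\Sigma|=\gamma+k^2=N(k). \]
The following lemma lists the properties that will be used in the next section.

\begin{lemma}\label{data}
The following statements hold.
\begin{enumerate}
 \item There is a real form $h$ of degree $2k$ which is negative on $\mc{P}$ and
positive on $B\setminus\mc{Q}$, and whose restriction to $B$ vanishes to order
exactly two at each point of $\mc{Q}$.
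 \item A real form of degree $k$ can take any prescribed real values on
$\mc{P}$.
 \item A real form of degree $2k$ can take any prescribed real values on
$\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The polynomial $s^2$ has degree $2k^2$ and is negative at each $\tau_{\ell,m}$.
Lemma~\ref{descent} gives a form $h$ of degree $2k$ with
$h(x(t),y(t),1)=s(t)^2$. The coefficient of $t^{2k^2}$ in $s^2$ is positive, so
$h$ is positive at $\nu(\infty)$. This proves (1).

For (3), let $H$ be the Lagrange polynomial which takes the prescribed values at
the roots of $s$, and which takes the value prescribed for $P_{\ell,m}$ at both
$\tau_{\ell,m}$ and $\bar\tau_{\ell,m}$. These data are invariant under
conjugation, so $H$ is real. Its degree is less than $k^2+2\gamma\leq2k^2$, and
Lemma~\ref{descent} applies with $d=2k$. The proof of (2) is the same, using
$2\gamma\leq k^2$.
\end{proof}

\section{The perturbation of the double curve}\label{sec:main}
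For $P\in\mc{P}$, let $g_P$ be the quadratic part of the Taylor expansion of $g$
at $P$. It is either positive definite or negative definite. By
Lemma~\ref{data}, there is a real form $a$ of degree $k$ such that
\begin{equation}\label{eqn:a}
 a(P)^2=-h(P)\quad\text{and}\quad a(P)g_P\text{ is positive definite}
\end{equation}
for every $P\in\mc{P}$. By the same lemma, there is a space $V$ of real forms of
degree $2k$ such that evaluation gives an isomorphism $V\rightarrow\R^\Sigma$.
For $\varepsilon>0$ and $b\in V$, define
\begin{equation}\label{eqn:f}
 f_{\varepsilon,b}=(g+\varepsilon^2a)^2+\varepsilon^4(h+b).
\end{equation}

We study $\varepsilon^{-4}f_{\varepsilon,b}$ near each point $R\in\Sigma$ in a
rescaled coordinate $\xi\in\R^2$. This gives a function
$F_R(\varepsilon,b;\xi)$ which remains smooth at $\varepsilon=0$.

First let $P\in\mc{P}$. We have
$g(P+\varepsilon\xi)=\varepsilon^2G(\varepsilon,\xi)$, where $G$ is a polynomial
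and $G(0,\xi)=g_P(\xi)$. The value of $\varepsilon^{-4}f_{\varepsilon,b}$ at
$P+\varepsilon\xi$ is
\[ F_P(\varepsilon,b;\xi)=\bigl(G(\varepsilon,\xi)+a(P+\varepsilon\xi)\bigr)^2
+(h+b)(P+\varepsilon\xi). \]
It follows from \eqref{eqn:a} that
\begin{equation}\label{eqn:modelP}
 F_P(0,0;\xi)=g_P(\xi)^2+2a(P)g_P(\xi).
\end{equation}
This function vanishes at $\xi_P:=0$, has a positive definite Hessian there, and
is positive elsewhere.

Next let $Q\in\mc{Q}$. The gradient of $g$ at $Q$ is not zero. So there is a
smooth local chart $\kappa(\rho,\sigma)$ with $\kappa(0,0)=Q$ and
$g(\kappa(\rho,\sigma))=\rho$. Write $\xi=(r,\sigma)$. The value of
$\varepsilon^{-4}f_{\varepsilon,b}$ at $\kappa(\varepsilon^2r,\sigma)$ is
\[ F_Q(\varepsilon,b;\xi)=\bigl(r+a(\kappa(\varepsilon^2r,\sigma))\bigr)^2
+(h+b)(\kappa(\varepsilon^2r,\sigma)). \]
In particular
\begin{equation}\label{eqn:modelQ}
 F_Q(0,0;\xi)=\bigl(r+a(\kappa(0,\sigma))\bigr)^2+h(\kappa(0,\sigma)).
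\end{equation}
By Lemma~\ref{data}, this function vanishes at $\xi_Q:=(-a(Q),0)$, has a
positive definite Hessian there, and is positive at all other points with small
$\sigma$.

We call a zero of a form \textit{nondegenerate} if the gradient vanishes there
and the Hessian, in an affine chart, is positive definite.

\begin{lemma}\label{perturb}
Let $\Sigma'$ be a subset of $\Sigma$. For every sufficiently small
$\varepsilon>0$ there is $b\in V$ such that $f_{\varepsilon,b}$ is nonnegative
and has exactly $|\Sigma'|$ zeros. These zeros are nondegenerate, and they tend
to the distinct points of $\Sigma'$ as $\varepsilon\rightarrow0$.
\end{lemma}
\begin{proof}
Let $R\in\Sigma$. There is a ball $U_R$ around $\xi_R$ on which the Hessian of
$F_R(\varepsilon,b;\cdot)$ is positive definite for all $(\varepsilon,b)$ near
$(0,0)$. By the implicit function theorem, this function has a critical point
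$\xi_R(\varepsilon,b)\in U_R$ which depends smoothly on $(\varepsilon,b)$, with
$\xi_R(0,0)=\xi_R$. By strict convexity, it is the unique minimum point in
$U_R$. Let
\[ \mu_R(\varepsilon,b)=F_R\bigl(\varepsilon,b;\xi_R(\varepsilon,b)\bigr) \]
be the minimum value. We have $\mu_R(0,0)=0$. The gradient in $\xi$ vanishes at
the critical point, so the partial differential of $\mu_R$ with respect to $b$
at $(0,0)$ is $b\mapsto b(R)$. By the choice of $V$, we can apply the implicit
function theorem once more. It gives a smooth function $b(\varepsilon)$, with
$b(0)=0$, such that
\[ \mu_R(\varepsilon,b(\varepsilon))=
\begin{cases} 0 & \text{if } R\in\Sigma',\\
\varepsilon & \text{if } R\in\Sigma\setminus\Sigma'.\end{cases} \]
Put $f_\varepsilon=f_{\varepsilon,b(\varepsilon)}$. For small $\varepsilon>0$,
each $R\in\Sigma'$ gives a nondegenerate zero $R(\varepsilon)$ of
$f_\varepsilon$, and $R(\varepsilon)\rightarrow R$.

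We claim that $f_\varepsilon$ is positive at every other point of $\PP^2(\R)$
when $\varepsilon$ is small. Suppose not. Then there are positive numbers
$\varepsilon_n\rightarrow0$ and points $X_n$, different from all the points
$R(\varepsilon_n)$, with $f_{\varepsilon_n}(X_n)\leq0$. Represent the $X_n$ by
unit vectors, and pass to a subsequence which converges to a point $X$. By
\eqref{eqn:f},
\[ \bigl(g(X_n)+\varepsilon_n^2a(X_n)\bigr)^2\leq
-\varepsilon_n^4\bigl(h+b(\varepsilon_n)\bigr)(X_n). \]
This implies that $g(X_n)=O(\varepsilon_n^2)$ and $h(X)\leq0$. Thus $X$ is a
real point of $C$ at which $h$ is not positive. Lemma~\ref{data} shows that
$X\in\Sigma$. In particular, we may return to the affine chart.

Let $\xi_n$ be the rescaled coordinate of $X_n$ at $X$. The sequence $\xi_n$ is
bounded. Indeed, if $X\in\mc{P}$, then $|g(X_n)|$ is comparable to $|X_n-X|^2$
because $g_X$ is definite, and so $|X_n-X|=O(\varepsilon_n)$. If $X\in\mc{Q}$,
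then $\xi_n=(r_n,\sigma_n)$ with $r_n=g(X_n)/\varepsilon_n^2$ and
$\sigma_n\rightarrow0$.

Every limit point $\xi$ of this sequence satisfies $F_X(0,0;\xi)\leq0$. By
\eqref{eqn:modelP} and \eqref{eqn:modelQ}, this forces $\xi=\xi_X$. Hence
$\xi_n\in U_X$ for large $n$. If $X\notin\Sigma'$, then the minimum of
$F_X(\varepsilon_n,b(\varepsilon_n);\cdot)$ on $U_X$ is $\varepsilon_n>0$, which
is a contradiction. If $X\in\Sigma'$, then the minimum is $0$ and is attained at
a single point. This gives $X_n=X(\varepsilon_n)$, again a contradiction.
\end{proof}

We can now state and prove the main result of the paper.

\begin{theorem}\label{main}
Let $k\geq1$ and $r\geq0$ be integers. There exists a nonnegative ternary form
of degree $2k$ with exactly $r$ zeros in $\PP^2(\R)$ if and only if
\[ r\leq\frac32k(k-1)+1. \]
The form can be chosen so that its zeros are nondegenerate, lie in $\R^2$, and
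impose independent conditions on forms of degree $2k$. In particular
$Z(k)=\frac32k(k-1)+1$.
\end{theorem}
\begin{proof}
The inequality is necessary by Lemma~\ref{upper}. Conversely, suppose that
$r\leq N(k)=|\Sigma|$. Choose a subset $\Sigma'$ with $r$ elements and apply
Lemma~\ref{perturb}. The points of $\Sigma'$ lie in $\R^2$ and impose
independent conditions by Lemma~\ref{data}. Both properties are open, so they
hold for the zeros when $\varepsilon$ is small.
\end{proof}

The first values that were not known are $Z(5)=31$ and $Z(6)=46$. The limit of
$Z(k)/(2k)^2$ considered by Choi, Lam and Reznick is $3/8$.

Our first application concerns the cone of nonnegative forms. The forms with
$N(k)$ zeros share the main properties of Robinson's sextic. The proof is the
usual argument with B\'ezout's theorem, compare \cite{clr,reznick}.

\begin{corollary}
Let $k\geq3$ and let $f$ be a nonnegative form of degree $2k$ with exactly
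$N(k)$ zeros. Then $f$ is irreducible over $\R$ and is not a sum of squares.
Every nonnegative form of degree $2k$ which vanishes at these zeros is a scalar
multiple of $f$.
\end{corollary}
\begin{proof}
Suppose that $f=f_1f_2$ with nonconstant real factors. Each factor has finitely
many zeros, so it has even degree $2k_i$ and does not change sign. By
Lemma~\ref{upper},
\[ N(k)\leq N(k_1)+N(k_2)=N(k)-3k_1k_2+1, \]
which is impossible. Thus $f$ is irreducible over $\R$.

Let $\tilde f$ be a nonnegative form of degree $2k$ which vanishes at the zeros
of $f$. Both forms are singular at these points. If $\tilde f$ is not a multiple
of $f$, then the two forms are coprime, and B\'ezout's theorem gives
$4N(k)\leq4k^2$. This contradicts \eqref{eqn:split}. Finally, if $f$ were a sum
of squares, then each square would be a scalar multiple of $f$, contrary to
irreducibility.
\end{proof}

Our second application concerns numerical integration. A \textit{positive
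cubature rule} of degree $d$ for a measure $\mu$ on $\R^2$ is a finite sum of
point masses, with positive weights, which gives the same integral as $\mu$ to
every polynomial of degree at most $d$. Let $M(d)$ be the least integer such
that every finite positive measure with compact support has a rule of this kind
with at most $M(d)$ nodes. Riener and Schweighofer prove that
$M(2k-1)\leq N(k)$ \cite{riener}. The leading term of their bound cannot be
improved.

\begin{corollary}
For every $k\geq1$ we have
\[ N(k)\leq M(2k)\leq M(2k+1)\leq N(k+1). \]
In particular $M(d)=\frac38d^2+O(d)$.
\end{corollary}
\begin{proof}
Only the first inequality needs a proof. Let $f$ be the form given by
Theorem~\ref{main} for $r=N(k)$, and let $\mu$ be the sum of the unit masses at
its zeros. A positive rule of degree $2k$ for $\mu$ gives the integral $0$ to
$f(x,y,1)$. Hence all its nodes are zeros of $f$. These zeros impose independent
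conditions on polynomials of degree at most $2k$, so the rule is equal to $\mu$.
Thus it has $N(k)$ nodes.
\end{proof}

\end{document}
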